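\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
\newtheorem{example}[Theorem]{Example}
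\numberwithin{equation}{section}

\title{Monotone Lagrangian tori for all mutations of the Clifford potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Vianna's tori realise every mutation of the disk potential of the Clifford torus in $\bP^2$. We prove the corresponding statement for $\bP^n$, and for every Fano manifold with an unobstructed toric degeneration. Each Laurent polynomial in the mutation class also yields a toric degeneration. The proof uses a wall-crossing formula to compare the number of mutations of a potential with the dimension of a deformation space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a Fano manifold of complex dimension $n\geq2$, with a K\"ahler form in the class $c_1(X)$. A Lagrangian torus $L\subset X$ is \emph{monotone} if the area of every disk with boundary on $L$ is half its Maslov index. Its basic invariant is the \emph{disk potential} $W_L\in\Z[H_1(L)]$, which counts holomorphic disks of Maslov index two through a point of $L$. By \cite{CO06}, the Clifford torus in $\bP^n$ has potential
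\[
W_{\rm Cl}=x_1+\dots+x_n+\frac1{x_1\cdots x_n}.
\]
One would like to know which other Laurent polynomials occur.

Mirror symmetry supplies candidates. Let $N=\Z^n$ and let $M$ be the dual lattice. A primitive vector $v\in M$ and a nonzero Laurent polynomial $F\in\C[v^\perp]$ define an automorphism
\[
\mu_{v,F}(x^a)=x^aF^{\pair va}
\]
of the fraction field of $\C[N]$. If $W$ and $\mu_{v,F}W$ are both Laurent polynomials, the second is a \emph{mutation} of the first with \emph{factor} $F$ \cite{GU10,ACGK12}. By a \emph{change of coordinates} we mean a change of basis of $N$ combined with a rescaling of the variables. The \emph{mutation class} of $W$ consists of all Laurent polynomials obtained from $W$ by finitely many mutations and changes of coordinates.

For $n=2$, the whole mutation class of $W_{\rm Cl}$ is realised by Vianna's tori \cite{Via16,PT20}. In higher dimensions, Pascaleff and Tonkonog realised single mutations of a toric fibre with factors $1+x_1+\dots+x_k$, and left iteration aside \cite[\S5]{PT20}. Chanda, Hirschi and Wang iterated mutations with factor $1+x$ by lifting Vianna's tori to $\bP^n$ \cite{CHW23}. For further constructions see \cite{Bre25,BP26,QL26}. These results concern particular sequences of mutations. In general the next factor is found by factorising part of the current potential. It need not be linear, and it does not come with a Lagrangian disk or solid torus along which to mutate. We show that it is realised all the same.

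\begin{Theorem}\label{thm:Pn}
Let $f$ be any Laurent polynomial in the mutation class of $W_{\rm Cl}$, and let $P$ be its Newton polytope. Up to a change of coordinates, $f$ is the disk potential of a monotone Lagrangian torus in $\bP^n$. Moreover, the toric Fano variety $X_P$ of the spanning fan of $P$ is a $\Q$-Gorenstein degeneration of $\bP^n$.
\end{Theorem}

Polynomials that are not related by a change of coordinates give tori that are not related by a symplectomorphism of $\bP^n$.

The second assertion is purely algebraic. Ilten showed that the toric varieties on the two sides of a mutation are fibres of one flat family \cite{Ilt12}. This does not transport smoothability along a chain of mutations, since the deformation space of a toric Fano variety can have several components. It does so for one step away from a variety with smooth deformation space \cite[Proposition 4.6]{KKPS19}. Corti conjectures that the toric degenerations of a generic Fano variety are given by the torus charts of a mirror cluster variety, and sketches a proof for surfaces \cite{Cor23}. Theorem \ref{thm:Pn} gives the passage from charts to degenerations for all charts reached by mutation. Related results for Gorenstein toric threefold singularities are due to Filip \cite{Fil25}.

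To state the general result, we count mutations. For $F$ irreducible, let $m_{v,F}$ be the largest $j\geq0$ such that $\mu_{v,F^j}W$ is a Laurent polynomial. With $F$ running over the irreducible elements of $\C[v^\perp]$ up to units, put
\[
r_v(W)=\sum_F m_{v,F},\qquad r(W)=\sum_v r_v(W).
\]
On the geometric side, put
\[
\delta(X)=h^0(X,-K_X)-\chi(X,T_X)+n-1 .
\]
A \emph{toric degeneration} of $X$ is a $\Q$-Gorenstein family over a disk whose central fibre is a toric Fano variety $X_P$ and whose other fibres are Fano manifolds deformation equivalent to $X$. It determines a monotone Lagrangian torus in $X$, see \S\ref{subsec:tori}. We call the potential of this torus the disk potential of the degeneration.

\begin{Theorem}\label{thm:main}
Let $W$ be the disk potential of a toric degeneration of $X$ to $X_P$.
\begin{enumerate}[\normalfont a)]
\item We have $r(W)\geq\delta(X)$.
\item If $r(W)=\delta(X)$, then every Laurent polynomial in the mutation class of $W$ is, up to a change of coordinates, the disk potential of a toric degeneration of $X$.
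\item If $X_P$ is unobstructed (Definition \ref{def:unobs}), then $r(W)=\delta(X)$.
\end{enumerate}
\end{Theorem}

\begin{cor}\label{cor:examples}
Let $X$ be a toric Fano manifold, a Fano complete intersection in projective space, or a Fano threefold which degenerates to a toric Fano threefold with ordinary double points. Then an entire mutation class of Laurent polynomials is realised by toric degenerations of $X$, and hence by monotone Lagrangian tori. Every member $f$ of the class has $r(f)=\delta(X)$. For toric $X$, it is the class of the potential of the monotone toric fibre.
\end{cor}

Thus every potential in Theorem \ref{thm:Pn} has exactly
\[
\delta(\bP^n)=\binom{2n+1}{n}-n^2-n-1=3,\ 22,\ 105,\ \dots
\]
irreducible mutations, counted with multiplicity. The first value is the valency of the Markov tree.

We do not construct the mutations one at a time. Instead, we show that there are too many geometric mutations for any algebraic one to be missed. The smoothing component of the pair formed by $X_P$ and its toric boundary has dimension $\delta(X)$ and carries a torus action. This forces it to contain many deformations of complexity one (\S\ref{subsec:count}). A wall-crossing formula turns these into at least $\delta(X)$ mutations of $W$ (\S\ref{sec:wall}). If $r(W)=\delta(X)$, there are no others. Since $r$ is invariant under mutation, the argument can be repeated, whether or not the later toric varieties are obstructed.

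\begin{remark}
We do not prove that every monotone torus in $\bP^n$, or every toric degeneration of $\bP^n$, comes from this mutation class. We also do not know whether the inequality in Theorem \ref{thm:main}a) can be strict.
\end{remark}

\section{Geometric Preliminaries}

We first place the toric degenerations of $X$ in a single parameter space. We then attach disk potentials to tori in its singular members, and describe the members of complexity one.

\subsection{A parameter space for degenerations}\label{subsec:Z}

Let $T=\Spec\C[M]$, with characters $\chi^m$. A \emph{Fano polytope} $P\subset N_\R$ is a lattice polytope with primitive vertices and $0$ in its interior. Its polar is $P^\circ=\{m:\pair ma\geq-1\text{ for all }a\in P\}$. The anticanonical ring of $X_P$ is
\[
R_P=\bigoplus_{d\geq0}\ \bigoplus_{m\in dP^\circ\cap M}\C\, t^d\chi^m ,
\]
and $t$ cuts out the toric boundary. This ring is a normal Gorenstein domain whose canonical module is generated in the multidegree of $t$. The quotient $R_P/(t)$ is reduced.

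\begin{defn}\label{def:unobs}
We call $X_P$ \emph{unobstructed} if the functor of graded deformations of $R_P$ is smooth.
\end{defn}

If $X_P$ is Gorenstein, this just says that $X_P$ has a smooth deformation space. Indeed, $H^1(X_P,-dK)=0$ for $d\geq0$, so $\Proj$ and the anticanonical ring identify the two deformation functors.

Fix an integer $d_0$. It will be chosen so that the finitely many rings $R_P$ used in a given argument are generated in degrees at most $d_0$. Let $\cH$ parametrise graded algebras $R$ with the Hilbert function $h^0(X,-dK_X)$, generated in degrees at most $d_0$, together with bases of $R_1,\dots,R_{d_0}$. It is an open subscheme of a multigraded Hilbert scheme \cite{HS04}, so it is quasi-projective and defined over $\Q$. Write $t$ for the first basis vector of $R_1$. Let $G$ be the connected group of changes of bases fixing $t$. The $G$-orbits in $\cH$ are the isomorphism classes of pairs $(R,t)$, and the stabilisers are the groups $\Aut(R,t)$.

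The anticanonical rings of Fano manifolds form an open subset of $\cH$. It is smooth, because $H^2(T)=0$ for the tangent bundle of a Fano manifold. Let $Z^\circ$ be its connected component containing the rings of $X$, and let $Z$ be the normalisation of the closure of $Z^\circ$. Then $Z$ is a $G$-variety defined over $\overline\Q$, and $Z\to\cH$ is finite. Pairs consisting of a deformation of $X$ and an anticanonical divisor form a stack of dimension $h^0(-K_X)-1-\chi(T_X)$. Hence
\begin{equation}\label{eq:dimZ}
\dim Z=\dim G+\delta(X)-n .
\end{equation}
For $z\in Z$, write $R_z$ for the algebra, $X_z=\Proj R_z$, $D_z=\{t=0\}$ and $U_z=X_z\setminus D_z$.

Call $z$ \emph{good} if $R_z$ is a normal Gorenstein domain with canonical module generated in degree one. This is an open condition. Divide the generator by $t$ and contract it with the Euler field. The result is a holomorphic volume form $\Omega_z$ on $U_z^{\rm reg}$. It is unique up to scale and can locally be chosen continuously in $z$. For $z\in Z^\circ$ its polar divisor is $D_z$.

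Call $z$ \emph{toric} if $(R_z,t)\cong(R_P,t)$ for a Fano polytope $P$. Since $X_P$ is klt, the anticanonical rings of a toric degeneration form a flat family. After extending $t$ and choosing bases, we obtain a map from a disk to $Z$ which sends the centre to a toric point. Conversely, a general curve through a toric point gives a toric degeneration. After acting by $G$, we may assume that the bases at a toric point $z$ consist of monomials. Then $z$ is defined over $\overline\Q$, and $T\subset G$ is the identity component of its stabiliser. By \eqref{eq:dimZ}, the orbit $Gz$ has codimension $\delta(X)$.

\subsection{Transplanting Lagrangian tori}\label{subsec:tori}

Fix a sufficiently divisible $\ell$. A \emph{metric} at $z$ is a Hermitian inner product on $(R_z)_\ell$. An orthonormal basis $(f_i)$ embeds $X_z$ in a projective space $\bP$, and $U_z$ is the part lying in an affine chart. Put
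\[
\varphi=\tfrac1\ell\log\sum|f_i/t^\ell|^2,\qquad\lambda=d^c\varphi,\qquad\omega=d\lambda ,
\]
with $d^c$ normalised so that $[\omega]=c_1$ for $z\in Z^\circ$. The function $\varphi$ is proper and bounded below on $U_z$. By Moser's theorem, all $(X_z,\omega)$ with $z\in Z^\circ$ are symplectomorphic to $X$.

\begin{defn}
Let $z$ be good. A Lagrangian torus $L\subset U_z^{\rm reg}$ is \emph{admissible} if $\lambda|_L$ is exact and the Maslov class of $L$ with respect to $\Omega_z$ vanishes.
\end{defn}

If $z\in Z^\circ$, a disk class $\beta$ with boundary on an admissible torus has area $\beta\cdot D_z$ and Maslov index $2\beta\cdot D_z$. So the torus is monotone. We always use the spin structure of the Lie group framing of a torus.

Let $z$ be good and fix a compact subset of $U_z^{\rm reg}$. Extend the $f_i$ to a local frame over $Z$. The family is smooth along the compact set. Thus, for $\tilde z$ near $z$, nearest point projection embeds a neighbourhood of this set in $U_{\tilde z}^{\rm reg}$. Apply Moser's argument to the linear path between $\lambda$ and its pullback. This corrects the embedding to an embedding $\iota$ for which $\iota^*\lambda-\lambda$ is exact. As $\tilde z\to z$, it converges smoothly to the inclusion. If $L$ is admissible, so is its \emph{transplant} $\iota(L)$.

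\begin{lemma}\label{lem:const}
For $\tilde z\in Z^\circ$ close to $z$, the disk potential of $\iota(L)\subset X_{\tilde z}$ does not depend on $\tilde z$. It is unchanged by the action of $G$, and constant along continuous paths of good points with metrics and admissible tori.
\end{lemma}

\begin{proof}
The disk potential is invariant under deformations of a monotone pair. As $Z$ is normal, $z$ has arbitrarily small neighbourhoods whose intersection with $Z^\circ$ is connected. This proves the first claim, and $G$-invariance is clear. Two nearby sets of data have transplants in a common fibre which are exact and $C^\infty$-close, for nearby metrics. They are therefore joined by a monotone deformation.
\end{proof}

At a toric point, take a metric invariant under the compact torus. The orbit on which $\varphi$ is minimal is admissible, and its first homology is $N$. We denote the resulting potential by $W(z)\in\Z[N]$. This is the disk potential of the toric degeneration.

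\begin{remark}\label{rem:curves}
As in \cite{NNU10,GM22}, we compare holomorphic curves in $X_{\tilde z}$ and $X_z$ as $\tilde z\to z$. Disks and strips of bounded area with boundary on transplanted tori have Gromov limits in $X_z$. The interior estimates take place in $\bP$, and the boundary estimates take place where the family is smooth. Suppose that the possible limits in some class form a compact manifold of regular, unbroken curves in $X_z^{\rm reg}$. Then the implicit function theorem identifies this manifold with the moduli space in $X_{\tilde z}$, and the evaluation maps keep their degrees. Both statements persist when the complex structure of $X_{\tilde z}$ is perturbed by a sufficiently small amount.
\end{remark}

The next lemma is essentially due to Galkin and Mikhalkin \cite{GM22}.

\begin{lemma}\label{lem:newt}
If $z$ is a toric point with polytope $P$, then $\Newt W(z)=P$.
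\end{lemma}

\begin{proof}
Disks of Maslov index two converge to stable disks of area one in $X_P$. Consider a disk component of area $A$ and boundary class $b\in N$. For $m\in\ell P^\circ\cap M$, the section $t^\ell\chi^m$ has $\pair mb+\ell A$ zeros on it. This number is nonnegative, so $b\in AP$. Summing over the components gives $\Newt W(z)\subset P$.

Suppose the total boundary class is a vertex $a$ of $P$. Then there are no sphere components, and each disk component has $b=Aa$. As $a$ is primitive, there is only one component. The sections $t^\ell\chi^m$ with $\pair ma=-\ell$ have no zeros on it. Hence it lies in the chart $\C\times(\C^*)^{n-1}$ of the ray through $a$, where the torus is a product of circles. It is one of the standard regular disks, so $x^a$ has coefficient $\pm1$ by Remark \ref{rem:curves}.
\end{proof}

\subsection{Deformations of complexity one}\label{subsec:cx1}

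Fix a Fano polytope $P$, a primitive $v\in M$, and $e\in N$ with $\pair ve=1$. Put $s=\chi^v$ and $T_v=\ker s$, and let $\bT_v\subset T_v$ be the compact torus. Let $Q_1,\dots,Q_k\subset v^\perp$ be lattice polytopes of positive dimension, and put
\[
\psi_i(m)=-\min_{a\in Q_i}\pair ma .
\]
Note that $\psi_i(m+v)=\psi_i(m)$. For $c\in(\C^*\cup\{\infty\})^k$, define
\begin{equation}\label{eq:theta}
\theta_m=\chi^m\prod_{i=1}^k(1-s/c_i)^{\psi_i(m)},\qquad
R(c)=\bigoplus_{d\geq0}\ \bigoplus_{m\in dP^\circ\cap M}\C\,t^d\theta_m .
\end{equation}
We call the $c_i$ the \emph{special points}. We have $s\theta_m=\theta_{m+v}$ and
\begin{equation}\label{eq:product}
\theta_m\theta_{m'}=\theta_{m+m'}\prod_i(1-s/c_i)^{\epsilon_i},\qquad
\epsilon_i=\psi_i(m)+\psi_i(m')-\psi_i(m+m')\geq0 .
\end{equation}
So, if all $c_i$ are finite, $R(c)$ is a ring if and only if
\begin{equation}\label{eq:ring}
m+m'+\Bigl(\sum\epsilon_i\Bigr)v\in(d+d')P^\circ\quad\text{for all lattice points }m\in dP^\circ,\ m'\in d'P^\circ .
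\end{equation}
This condition does not involve $c$. When it holds, the $R(c)$ form a flat family over the affine space with coordinates $1/c_i$. Families of this kind appear in \cite{Ilt12}. The order of vanishing at $s=0$ filters $R(c)$ with associated graded ring $R_P$. In particular, $R(c)$ is a normal Gorenstein domain generated in degrees at most $d_0$. Rescaling all $c_i$ by one constant does not change the isomorphism class of $(R(c),t)$.

Now let $z$ be a toric point with polytope $P$ and monomial bases. Write $\tau\cdot z'$ for the action of the one-parameter subgroup $e$. We fix its sign so that the limit as $\tau\to0$ replaces an ideal by its initial forms of lowest $e$-weight. Put
\[
Z_v=\{z'\in Z: z'\text{ is fixed by }T_v\text{ and }\lim_{\tau\to0}\tau\cdot z'=z\}.
\]
The following lemma uses the standard description of torus actions of complexity one \cite{AH06,PS11}.

\begin{lemma}\label{lem:structure}
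Let $z'\in Z_v$. Then $(R_{z'},t)\cong(R(c),t)$ for some $k\geq0$, some $Q_1,\dots,Q_k$, and distinct $c_i\in\C^*$. Under this isomorphism $\Omega_{z'}$ is the invariant volume form of $T$, and the family over $\tau\mapsto\tau\cdot z'$ is $R(c/\tau)$.
\end{lemma}

\begin{proof}
The ring $R'=R_{z'}$ is graded by $(M/\Z v)\oplus\Z$, and we identify $M/\Z v$ with $e^\perp$. It has a filtration with associated graded ring $R_P$. Hence $R'$ is a normal Gorenstein domain, $R'/(t)$ is reduced, and the filtration comes from a valuation $\nu$. The multidegree of a generator of the canonical module is determined by the Hilbert series, so it equals that of $t$.

The rational functions of multidegree zero form the function field of a smooth projective curve $C$. On this field, $\nu$ is the order of vanishing at a point $0\in C$. Choose homogeneous rational functions $\chi^m$ of multidegree $(m,0)$, multiplicatively in $m\in e^\perp$. Dividing the generator of the canonical module by $t$ gives a top form
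\[
\widetilde\Omega=\eta\wedge d\log\chi^{m_1}\wedge\dots\wedge d\log\chi^{m_{n-1}}\wedge d\log t
\]
on $\Spec R'$. Here $m_1,\dots,m_{n-1}$ is a basis of $e^\perp$ and $\eta$ is a rational one-form on $C$. The divisor of $\widetilde\Omega$ is minus the reduced divisor $\{t=0\}$.

Let $E$ be an invariant prime divisor of $\Spec R'$. Its valuation restricts to $\C(C)$ either trivially or as $\kappa\ord_p$, with $p\in C$ and $\kappa\geq1$. In the second case we say that $E$ lies over $p$. Every $p$ has a divisor over it, since otherwise $\cO(C\setminus\{p\})\subset R'_0=\C$. The valuation of $E$ is monomial in $t$, the $\chi^m$ and a local parameter at $p$. Therefore
\[
\ord_E\widetilde\Omega=\kappa(\ord_p\eta+1)-1
\]
if $E$ lies over $p$, and $\ord_E\widetilde\Omega=-1$ if $E$ lies over no point. It follows that $\eta$ has no zeros and at most simple poles. It also follows that the divisors outside $\{t=0\}$ are those over the regular points of $\eta$, and that they have $\kappa=1$.

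The multidegree zero part of $R'[t^{-1}]$ contains an element with $\nu=-1$, because the same is true for $R_P$. So $0$ is a pole of $\eta$. Hence $C=\bP^1$, and $\eta$ is a multiple of $ds/s$ for a coordinate $s$ vanishing at $0$.

A divisor $E$ over $c\in\C^*$ defines $a_E\in v^\perp$ by $\pair m{a_E}=\ord_E\chi^m$. Let $Q_c$ be the convex hull of these vectors. After multiplying the $\chi^m$ by rational functions of $s$, we may assume that $0\in Q_c$ for all $c$, and that $\nu(\chi^m)=0$. Let $c_1,\dots,c_k$ be the points with $Q_c\neq\{0\}$, and let $Q_i=Q_{c_i}$. Put $\chi^{m+lv}=\chi^ms^l$.

By normality, a homogeneous function $t^d\chi^mg(s)$ lies in $R'$ if and only if it has nonnegative order along every invariant prime divisor. The divisors over $\C^*$ require $\ord_{c_i}g\geq\psi_i(m)$ and allow no other poles in $\C^*$. The remaining divisors either exclude the multidegree $(m,d)$ or bound $\ord_0g$ and $\ord_\infty g$ from below. So this homogeneous piece has a basis $t^d\theta_{m+lv}$, with $l$ in an interval. Since $\nu(t^d\theta_{m+lv})=l$ and the associated graded ring is $R_P$, the interval is given by $m+lv\in dP^\circ$. Thus $R'=R(c)$. The family over $\tau\mapsto\tau\cdot z'$ is the Rees algebra of the filtration, which is $R(c/\tau)$.
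\end{proof}

Suppose the $c_i\in\C^*$ are distinct, and let $U$ be the spectrum of the span of all $\theta_m$. The function $s\colon U\to\C^*$ is $T_v$-invariant, and $U$ agrees with $T$ away from the special points. Let $a$ be a vertex of $Q_j$. Choose $m$ in the interior of the cone on which $\psi_j=-\pair\cdot a$, and invert $\theta_m$ and all $1-s/c_i$ with $i\neq j$. This gives a smooth open subset
\begin{equation}\label{eq:chart}
U_{j,a}\cong T_v\times\bigl(\C^*\setminus\{c_i:i\neq j\}\bigr)
\end{equation}
with coordinates $s$ and $\chi^m(1-s/c_j)^{-\pair ma}$, for $m\in e^\perp$.

\section{A Wall-Crossing Formula in Complexity One}\label{sec:wall}

In this section we show that moving a torus across a special point mutates its disk potential. We follow the method of \cite[Lecture 11]{Sei13} and \cite{PT20}; see also \cite{Ach22} for smoothings of toric cones. Here the special fibre may be very singular, and the mutation factor depends on the smoothing. We determine only its Newton polytope, which will be enough.

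\subsection{Tori over loops}

Let $z'\in Z$ with $R_{z'}=R(c)$, where the $c_i\in\C^*$ are distinct and $\Omega_{z'}$ is the invariant form of $T$. We use $\bT_v$-invariant metrics. On the fibre of $s$ over a non-special point, $\varphi$ is a proper strictly convex function of $\log|\chi|$. It attains its minimum $\bar\varphi(s)$ on a single $\bT_v$-orbit. Along these orbits $\lambda=s^*d^c\bar\varphi$, and $dd^c\bar\varphi$ is the reduced symplectic form, which is positive.

The function $\bar\varphi$ is bounded near each $c_i$, since \eqref{eq:chart} provides a local section of $s$. So it extends subharmonically to $\C^*$, with no mass at $c_i$. It tends to $+\infty$ at $0$ and $\infty$, since $\varphi$ is proper.

By a \emph{loop} we mean a smooth embedded loop $\gamma\subset\C^*\setminus\{c_i\}$ which winds once anticlockwise around $0$. The minimal orbits over $\gamma$ form a Lagrangian torus $L_\gamma\subset T$, and we identify $H_1(L_\gamma)$ with $H_1(T)=N$. Its Maslov class vanishes, since $ds/s$ has winding number zero along $\gamma$. Hence $L_\gamma$ is admissible if and only if the \emph{flux} $\int_\gamma d^c\bar\varphi$ is zero. In that case we call $\gamma$ \emph{balanced}. The flux is negative on small circles and positive on large ones. The difference of two fluxes is the signed area between the loops.

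\begin{lemma}\label{lem:balance}
Every loop $\gamma$ is isotopic through loops to a balanced one. The potential $W(z',\gamma)$ of the resulting torus is well defined. It is constant when $z'$, $c$, the metric and $\gamma$ vary continuously.
\end{lemma}

\begin{proof}
Given a path of such data, choose a path of diffeomorphisms $\C^*\cong S^1\times\R$ in which the loops become $S^1\times\{0\}$. Let $\vartheta_i$ be the first coordinate of $c_i$, and put $b(\vartheta)=\prod_i(1-\cos(\vartheta-\vartheta_i))$. The graphs of $\sigma b$, for $\sigma\in\R$, avoid the special points and sweep out a set of full measure. Their flux increases strictly from negative to positive values. So exactly one of them is balanced. It varies continuously, and it is the original loop whenever that loop is balanced. Now apply Lemma \ref{lem:const}.
\end{proof}

\begin{lemma}\label{lem:limit}
Suppose that $z'$ tends to a toric point $z$ in such a way that each $c_i$ tends to $0$ or $\infty$, and the basis \eqref{eq:theta}, suitably rescaled, tends to the monomial basis. Then, for a fixed loop $\gamma\subset\C^*$, we eventually have $W(z',\gamma)=W(z)$.
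\end{lemma}

\begin{proof}
Declare the rescaled basis to be orthonormal. Then $\bar\varphi$ converges smoothly on compact subsets of $\C^*$ to a proper strictly convex function of $\log|s|$. So there are balanced round circles whose tori converge to the admissible orbit in $U_z$. Eventually $\gamma$ is isotopic to these circles through loops, because the special points leave every compact set. Apply Lemmas \ref{lem:const} and \ref{lem:balance}.
\end{proof}

\subsection{Crossing a special point}

We use the following case of \cite[Theorem 1.1]{PT20}. Our divisor may be singular, so we recall the argument.

\begin{lemma}\label{lem:PT}
Let $\tilde z\in Z^\circ$, and let $L,L'\subset U_{\tilde z}$ be admissible tori with rank one local systems $\rho,\rho'$. If the Floer cohomology of $(L,\rho)$ and $(L',\rho')$ in $U_{\tilde z}$ is nonzero, then $W_L(\rho)=W_{L'}(\rho')$.
\end{lemma}

\begin{proof}
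Perturb the tori to be transverse, and take generic almost complex structures which are standard near $D_{\tilde z}$. The Floer complex is $\Z$-graded by $\Omega_{\tilde z}$. By positivity of intersections, its differential in $X_{\tilde z}$ is $\partial=\partial_0+\partial_1+\cdots$. Here $\partial_j$ counts strips with intersection number $j$ with $D_{\tilde z}$, and has degree $1-2j$. By \cite{Oh95}, we have $\partial^2=\pm(W_L(\rho)-W_{L'}(\rho'))\,{\rm id}$. The degree zero part of this identity says that $W_L(\rho)-W_{L'}(\rho')$ acts by zero on the cohomology of $\partial_0$.
\end{proof}

Let $z$ be a toric point and $z'\in Z_v$, with $c_i$ and $Q_i$ as in Lemma \ref{lem:structure}. Choose coordinates $\C^*\cong S^1\times\R$ which are polar outside a compact set, and in which $c_i=(\vartheta_i,0)$ with distinct $\vartheta_i$. The graph of a function $g$ with all $g(\vartheta_i)\neq0$ is a loop. Its \emph{type} is the set $I=\{i:g(\vartheta_i)>0\}$ of special points which it encloses. The functions of a given type form a convex set, so the potential of the loop depends only on $I$. We denote it by $W_I$. Applying Lemmas \ref{lem:balance} and \ref{lem:limit} to $\tau\cdot z'$ and a small circle gives
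\begin{equation}\label{eq:empty}
W_\emptyset=W(z).
\end{equation}

\begin{Theorem}\label{thm:wall}
There are $F_1,\dots,F_k\in\Z[v^\perp]$ with $\Newt F_j=Q_j$ such that
\[
W_{I\cup\{j\}}=\mu_{v,\pm F_j}W_I
\]
for all $I$ and all $j\notin I$.
\end{Theorem}

\begin{proof}
\emph{Step 1: the loops.} For each pair $(I,j)$ we choose balanced graphs $\gamma,\gamma'$ of types $I$ and $I\cup\{j\}$ which cross transversely at exactly two points. They bound two bigons. One of these, $\Lambda_j$, contains $c_j$. The other, $\Lambda'$, contains no special point. We arrange that the germs of $\gamma,\gamma'$ along $\partial\Lambda_j$ do not depend on $I$.

To do so, start with a graph $g_0$ through all the $c_i$ whose flux is zero. For each $j$, fix two arcs close to $g_0$ which bound a small bigon $\Lambda_j$ around $c_j$ and cross at its corners. Extend them to graphs of the required types, close to $g_0$, such that $\Lambda'$ has smaller area than $\Lambda_j$. Then correct both fluxes over an interval away from the $\vartheta_i$. In Darboux coordinates, this is done by adding multiples of a bump function. The larger multiple is added to $\gamma$, so no crossings are created.

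\emph{Step 2: strips in $U_{z'}$.} The tori $L=L_\gamma$ and $L'=L_{\gamma'}$ meet cleanly in two $\bT_v$-orbits $C_p$ and $C_q$, lying over the crossing points. Both bigons are holomorphic strips from the same crossing point, say $p$, to the other. By exactness, every nonconstant holomorphic strip $u$ with boundary on $L$ and $L'$ runs from $C_p$ to $C_q$, and all such strips have the same area. In particular, there is no breaking or bubbling.

In the universal cover of $\C^*$, the domain covered by $s\circ u$ is an alternating sum of consecutive bigons. Its multiplicities are nonnegative, so it is a single bigon. Thus, up to translation, $u$ is a holomorphic section of $s$ over $\Lambda_j$ or $\Lambda'$.

Let $u$ be a section over $\Lambda_j$. For $m\in e^\perp$, the meromorphic function $\chi^m\circ u$ can have a zero or pole only at $c_j$. Its order there is $\pair ma$, where $a\in v^\perp$ is the class of $\partial u$ in $H_1(T)$. As $\theta_m\circ u$ is holomorphic, $\pair ma+\psi_j(m)\geq0$ for all $m$. Hence $a\in Q_j$.

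If $a$ is a vertex of $Q_j$, then $u$ lies in the chart \eqref{eq:chart}. There it is a holomorphic map $\Lambda_j\to T_v$ whose absolute value is prescribed on the boundary. By solving the Dirichlet problem, we see that these maps form a single free $\bT_v$-orbit. They are regular. Indeed, the linearised operator is an extension of two surjective operators: that of the bigon in $\C^*$, and that of the trivial bundle ${\rm Lie}\,T_v$ with boundary condition ${\rm Lie}\,\bT_v$. Evaluation at either end is a diffeomorphism. The same description applies to all sections over $\Lambda'$, whose boundary class is $0$.

\emph{Step 3: strips in a smooth fibre.} Transplant the finitely many tori from Step 1 to $U_{\tilde z}$ by one embedding $\iota$, where $\tilde z\in Z^\circ$ is close to $z'$. Perturb the complex structure slightly on a compact set, so that all strips are regular. For each pair $(I,j)$, the strips form a closed manifold. Its dimension is $n-1$, because the Maslov classes vanish and the strips above have this expected dimension.

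The maximum principle in the affine chart of $\bP$ keeps the strips in a compact set. By Remark \ref{rem:curves}, each of them is close to one of the sections from Step 2. Let $n_a$ be the degree of the evaluation map to the output end, on the strips over $\Lambda_j$ with boundary class $a$. Then $n_a=0$ for $a\notin Q_j$, and $n_a=\pm1$ if $a$ is a vertex of $Q_j$. The strips over $\Lambda'$ have degree $\pm1$. Put
\[
F_j=\sum_an_ax^a,\qquad\text{so that}\quad\Newt F_j=Q_j .
\]
The strips over $\Lambda_j$ only involve the parts of the tori near $\partial\Lambda_j$, together with their invariant framings. These do not depend on $I$. So $F_j$ is independent of $I$, up to an overall sign.

\emph{Step 4: Floer cohomology.} Let $\rho\colon N\to\C^*$ be a local system on $T$, and let $\zeta\in\C^*$. Equip $L$ with $\rho$, and equip $L'$ with $\rho'(b)=\rho(b)\zeta^{\pair vb}$. The two local systems agree on $C_p$ and $C_q$. The orientation local systems on $C_p$ and $C_q$ are trivial, since they are $\bT_v$-equivariant before transplanting. By the Morse--Bott description of Floer cohomology \cite{Poz99,FOOO09,Sch16}, the Floer complex in $U_{\tilde z}$ is the cone of a map between $H^*(C_p;\C)$ and $H^*(C_q;\C)$. This map is defined by the strips and preserves degree. On $H^0$ it is the sum of the degrees from Step 3, weighted by holonomy.

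The oriented boundary of $\Lambda_j$ runs forwards along one arc of $\gamma'$. The oriented boundary of $\Lambda'$ runs backwards along the complementary arc. So the weight of a strip over $\Lambda_j$ of class $a$ is $\zeta\rho(a)$ times the weight of a strip over $\Lambda'$. Up to a nonzero constant, the map on $H^0$ is therefore
\[
1\mp\zeta F_j(\rho).
\]
If it vanishes, the Floer cohomology is nonzero, and Lemma \ref{lem:PT} gives $W_{I\cup\{j\}}(\rho')=W_I(\rho)$. Since $F_j(\rho)=F_j(\rho')$, it vanishes exactly when $\rho(b)=\rho'(b)(\pm F_j(\rho'))^{\pair vb}$. This proves the formula at every $\rho'$ with $F_j(\rho')\neq0$, and hence identically.
\end{proof}

\section{Realising the Mutations}

We now count the mutations of a potential in two ways. The first count is algebraic and invariant under mutation. The second comes from deformations of $R_P$. Their comparison drives the induction.

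\subsection{Newton polytopes and valuations}

Given $v$, write $W=\sum_hW_h$, where $W_h$ is supported on $\{a:\pair va=h\}$. Then $\mu_{v,F}W=\sum_hW_hF^h$. This is a Laurent polynomial if and only if $F^{-h}$ divides $W_h$ for all $h<0$. In particular, every mutation is a composition of mutations with irreducible factors and a change of coordinates.

Suppose that $P=\Newt W$ is a Fano polytope and that $P'$ is the Newton polytope of a mutation $\mu_{v,F}W$. Then $P'$ is also Fano \cite[Proposition 2]{ACGK12}. Put $\psi(m)=-\min\pair m{\Newt F}$. Taking minima term by term gives $\min\pair m{P'}=\min\pair{m-\psi(m)v}P$. Hence
\begin{equation}\label{eq:polar}
m\longmapsto m+\psi(m)v\quad\text{is a bijection }P^\circ\to P'^\circ .
\end{equation}

\begin{example}
For $n=3$, write $W_{\rm Cl}=x(1+y+w)+x^{-3}y^{-1}w^{-1}$. Mutating with factor $1+y+w$ gives $x\bigl(1+q(1+y+w)^3\bigr)$, where $q=x^{-4}y^{-1}w^{-1}$. This admits a further mutation, with the irreducible factor $F=1+q(1+y)^3$ and with $v$ taking the values $-1,0,4$ on $x,y,w$. The result is the Laurent polynomial
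\[
\frac xF\Bigl(1+q\,(1+y+wF^4)^3\Bigr).
\]
\end{example}

The next lemma rests on the classification of valuations of discrepancy zero in \cite[\S2.1]{Cor23}, whose proof we include.

\begin{lemma}\label{lem:invariant}
The number $r(W)$ is invariant under mutation.
\end{lemma}

\begin{proof}
Let $\Omega^\vee$ be the invariant volume form on $T^\vee=\Spec\C[N]$. Let $\cE(W)$ be the set of divisorial valuations $E$ of the function field with $\ord_E\Omega^\vee=0$ and $\ord_EW\geq0$. As $T^\vee$ is smooth, the elements of $\cE(W)$ with centre on $T^\vee$ are exactly the prime divisors of $T^\vee$.

Let $E$ be any other divisorial valuation with $\ord_E\Omega^\vee=0$. Then $\ord_Ex^a=j\pair va$ for a primitive $v$ and some $j\geq1$. Choose coordinates with $\ord_Ex_1=j$ and $\ord_Ex_i=0$ for $i>1$. On $\C\times(\C^*)^{n-1}$, the log discrepancy of $E$ is $j+1$. Its centre is a proper subvariety of $\{x_1=0\}$, since that divisor is a pole of $\Omega^\vee$. Take local equations $x_1,g_1,\dots,g_l$ of the centre, with $g_i\in\C[v^\perp]$. The log discrepancy is at least $j+\sum\ord_Eg_i$, with equality only if $E$ is monomial in these equations \cite[\S5]{JM12}. Hence $l=1$, the centre is cut out by $x_1$ and an irreducible $F\in\C[v^\perp]$, and $E$ is monomial with weights $(j,1)$. Conversely, each triple $(v,F,j)$ defines such a valuation, and
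\[
\ord_EW=\min_h\,(jh+\ord_FW_h).
\]
This is nonnegative if and only if $j\leq m_{v,F}$. So $\cE(W)$ consists of the prime divisors of $T^\vee$ and $r(W)$ further valuations.

Let $W'=\mu_{v,F}W$ be a mutation with $F$ irreducible. The map $\mu_{v,F}$ preserves $\Omega^\vee$, so it induces a bijection $\cE(W)\to\cE(W')$. It is an automorphism of $T^\vee\setminus\{F=0\}$, so it permutes the prime divisors of this open set. Counting the remaining valuations gives $r(W)+1=r(W')+1$.
\end{proof}

\subsection{Counting deformations}\label{subsec:count}

Fix a toric point $z$ with polytope $P$ and monomial bases. The first half of the following proof adapts an argument of Brion \cite{Bri99} to a fixed point which is not attractive.

\begin{prop}\label{prop:lower}
One can choose points $z_v\in Z_v$, with $k_v$ special points each, such that
\[
\delta(X)\leq\sum_vk_v .
\]
If equality holds, then for each $v$ the ratios $c_2/c_1,\dots,c_{k_v}/c_1$ are algebraically independent over $\overline\Q$.
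\end{prop}

\begin{proof}
Let $o=\dim Gz=\dim G-n$. Take a $T$-invariant affine neighbourhood of $z$ in $Z$. On it, choose $T$-eigenfunctions $g_1,\dots,g_o$ which vanish at $z$ and whose differentials form a basis of $T_z^*(Gz)$. Shrink the neighbourhood invariantly, so that these differentials are independent along every $G$-orbit. All of this can be done over $\overline\Q$. Let $S$ be the common zero set of the $g_i$. Then $\dim_zS\geq\delta(X)$, and
\begin{equation}\label{eq:slice}
\dim(S\cap Gz')=n-\dim\Aut(R_{z'},t)\qquad\text{for }z'\in S.
\end{equation}

The point $z$ is an isolated $T$-fixed point of $S$. Indeed, the algebra at a nearby fixed point is a domain with the multigraded Hilbert function of $R_P$, so it is isomorphic to $R_P$. Such points lie in finitely many $G$-orbits, and \eqref{eq:slice} applies.

Put $S_v=S\cap Z_v$. We claim that
\begin{equation}\label{eq:brion}
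\dim_zS\leq\sum_v\dim S_v .
\end{equation}
Each $S_v$ is a closed subset of $S$ with a positively graded coordinate ring. So there are $\dim S_v$ eigenfunctions on $S$ whose only common zero on $S_v$ is $z$. If \eqref{eq:brion} fails, the common zero set of all these functions has a component $S'$ of positive dimension through $z$. The torus acts nontrivially on $S'$. Hence the fibre of $S'\to S'/\!/T$ through $z$ has positive dimension, and contains an orbit other than $z$ with $z$ in its closure. This closure is an affine toric variety with fixed point $z$. It therefore contains a one-dimensional orbit with $z$ in its closure. That orbit lies in some $S_v$, which is a contradiction.

If $\dim S_v=0$, take $z_v=z$ and $k_v=0$. Otherwise, choose $z_v\in S_v$ whose coordinates have transcendence degree $\dim S_v$ over $\overline\Q$. By Lemma \ref{lem:structure}, the pair $(R_{z_v},t)$ is defined over the algebraic closure $K$ of the field generated by the ratios $c_i/c_1$. Thus $Gz_v$ is defined over $K$. The point $z_v$ lies on the $K$-variety $S\cap Gz_v$. By \eqref{eq:slice}, this variety has dimension at most one, and dimension zero if $k_v=0$. It follows that $k_v\geq1$ and
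\[
\dim S_v\leq{\rm trdeg}_{\overline\Q}K+1\leq k_v .
\]
Together with \eqref{eq:brion}, this proves both assertions.
\end{proof}

\begin{prop}\label{prop:upper}
If $X_P$ is unobstructed, then $r(W(z))\leq\delta(X)$.
\end{prop}

\begin{proof}
The scheme $\cH$ is smooth at $z$, so it agrees with $Z$ there. By \cite{BB73}, both $Z_v$ and $O_v=Gz\cap Z_v$ are smooth at $z$. Their tangent spaces are the parts of $T_zZ$ and $T_z(Gz)$ whose weights lie on one open ray, and different $v$ give different rays. Hence
\[
\sum_v{\rm codim}(O_v,Z_v)\leq{\rm codim}(Gz,Z)=\delta(X).
\]
It remains to show that $k=r_v(W(z))$ is at most ${\rm codim}(O_v,Z_v)$.

List the irreducible factors $F_1,\dots,F_k$ in direction $v$ with their multiplicities, and put $Q_i=\Newt F_i$. By Lemma \ref{lem:newt}, we may apply \eqref{eq:polar} to the mutation with factor $F_1\cdots F_k$. Convexity of the mutated polar polytope is then precisely condition \eqref{eq:ring}. So the algebras $R(c)$, with bases \eqref{eq:theta}, define a morphism $\C^k\to Z_v$ in the coordinates $1/c_i$. It sends $0$ to $z$.

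Suppose that some $c_i$ is finite. Units of $\cO(U)$ are homogeneous, and \eqref{eq:product} shows that $\theta_m$ is a unit only if $m$ is constant on $Q_i$. So the group of units modulo constants has rank less than $n$, and $U$ is not a torus. Thus the preimage of $O_v$ in $\C^k$ is $\{0\}$. Near $z$, the subvariety $O_v$ is cut out of $Z_v$ by ${\rm codim}(O_v,Z_v)$ equations. By Krull's theorem, this number is at least $k$.
\end{proof}

\subsection{Realising mutations by induction}

The following is the inductive step.

\begin{prop}\label{prop:step}
Let $z$ be a toric point and $W=W(z)$. Then $r(W)\geq\delta(X)$. Suppose that equality holds. Let $\mu_{v,F}W$ be a mutation with $F$ irreducible and with Newton polytope $P'$, and assume that $R_{P'}$ is generated in degrees at most $d_0$. Then there is a toric point $z^+$ such that $W(z^+)=\mu_{v,F}W$ up to a change of coordinates.
\end{prop}

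\begin{proof}
Take the points $z_v$ of Proposition \ref{prop:lower}. Apply Theorem \ref{thm:wall} to $z_v$, crossing its $k=k_v$ special points in turn. By \eqref{eq:empty}, the result is a mutation of $W$ with factor $\pm F_1\cdots F_k$. No $F_i$ is a unit, since $\dim Q_i>0$. Therefore $k_v\leq r_v(W)$, and
\[
\delta(X)\leq\sum_vk_v\leq\sum_vr_v(W)=r(W).
\]

Now suppose that equality holds, and fix $(v,F)$ as in the statement. Then $k=r_v(W)$. So the $F_i$ are irreducible, and they are all the irreducible factors in direction $v$, up to units. After a change of coordinates, we may thus assume that $\mu_{v,F}W=W_{\{j\}}$ and $\Newt F=Q_j$ for some $j$. We will obtain $z^+$ by sending $c_j$ to $0$ and the other special points to $\infty$.

Let $B=\C^k$, with coordinates $c_j$ and $1/c_i$ for $i\neq j$. Put
\[
\theta'_m=\chi^m(1-c_j/s)^{\psi_j(m)}\prod_{i\neq j}(1-s/c_i)^{\psi_i(m)},
\]
and consider the span of the $t^d\theta'_m$ with $m\in dP'^\circ\cap M$. For $c_j\neq0$ we have $\theta'_{m+\psi_j(m)v}=(-c_j)^{\psi_j(m)}\theta_m$. So this span is $R(c)$, by \eqref{eq:polar}. Products of the $\theta'_m$ are combinations of the $\theta'_m$ with coefficients polynomial on $B$. Hence the spans form a flat family of algebras over all of $B$, with fibre $R_{P'}$ at the origin. Each member has a filtration with associated graded ring $R_P$ or $R_{P'}$, so it is generated in degrees at most $d_0$. We obtain a morphism $B\to\cH$, defined over $\Q$.

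Let $c^0\in B$ be given by the special points of $z_v$. Their ratios are algebraically independent, by Proposition \ref{prop:lower}. After rescaling $s$, the coordinates of $c^0$ are algebraically independent as well. Acting by $G$, we may assume that $z_v$ lies over the image of $c^0$. Let $\widetilde B$ be the normalisation of an irreducible component of $B\times_\cH Z$ through $(c^0,z_v)$. The map $\widetilde B\to B$ is finite. Its image is defined over $\overline\Q$ and contains $c^0$, so it is surjective. It is therefore open and closed in the analytic topology.

Fix a loop $\gamma$ of type $\{j\}$. Let $B_\gamma\subset B$ be the set where $c_j$ lies inside $\gamma$ and the other special points lie outside. It is a product of disks containing $0$ and $c^0$. Let $\widetilde B_\gamma$ be the connected component of its preimage containing a point over $(c^0,z_v)$. It maps onto $B_\gamma$, so it contains a point over $0$. The image of this point in $Z$ is a toric point $z^+$ with polytope $P'$.

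As $\widetilde B$ is normal, the part of $\widetilde B_\gamma$ where the special points are distinct and lie in $\C^*$ is connected and dense. On it, the potential of $\gamma$ is constant by Lemma \ref{lem:balance}, and so equals $W_{\{j\}}$. Lemma \ref{lem:limit} now gives $W(z^+)=W_{\{j\}}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:Pn} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part a) is the first assertion of Proposition \ref{prop:step}. Part c) follows from it and Proposition \ref{prop:upper}.

For b), let $W=f_0,f_1,\dots,f_l$ be a chain of mutations with irreducible factors and changes of coordinates. The Newton polytopes $P_i$ of the $f_i$ are Fano. Choose $d_0$ so that all the rings $R_{P_i}$ are generated in degrees at most $d_0$. The given degeneration defines a toric point of $Z$ with potential $f_0$. Suppose that $f_i$ is the potential of a toric point, up to a change of coordinates. By Lemma \ref{lem:invariant}, we have $r(f_i)=r(W)=\delta(X)$. So Proposition \ref{prop:step} gives a toric point for $f_{i+1}$. A general curve through the last toric point is the required degeneration.
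\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
By Theorem \ref{thm:main} and Lemma \ref{lem:invariant}, it suffices to find an unobstructed Gorenstein toric degeneration in each case.

A toric Fano manifold is a degeneration of itself. It is unobstructed since $H^2(X,T_X)=0$, and the associated torus is the monotone toric fibre.

A Fano complete intersection of degrees $d_1,\dots,d_p$ in a projective space $\bP$ degenerates to the normal toric complete intersection
\[
Y=\Bigl\{\prod_{i\in I_j}y_i=y_0^{d_j}\text{ for }j=1,\dots,p\Bigr\},
\]
where the $I_j$ are disjoint sets of $d_j$ nonzero indices \cite[\S2.1]{ILP13}. We have $H^1(Y,N_{Y/\bP})=0$ and $H^2(Y,T_\bP|_Y)=0$. Hence ${\rm Ext}^2(\Omega_Y,\cO_Y)=0$, and $Y$ is unobstructed.

Fano threefolds with Gorenstein terminal singularities are unobstructed by \cite{Nam97}. This covers the last case; the families which occur are listed in \cite{Gal18}.
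\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Pn}]
Apply Corollary \ref{cor:examples} to $\bP^n$, whose monotone toric fibre has potential $W_{\rm Cl}$. Up to a change of coordinates, $f$ is the disk potential of a toric degeneration. Its central fibre is $X_P$ by Lemma \ref{lem:newt}. Its other fibres are Fano manifolds of dimension $n$ and index $n+1$, and so are isomorphic to $\bP^n$.
\end{proof}

\end{document}
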